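\documentclass[a4paper]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\def\epsilon{\varepsilon}
\def\ZZ{\mathbb{Z}}
\def\QQ{\mathbb{Q}}
\def\RR{\mathbb{R}}
\def\ua{\underline{a}}
\def\HD{\operatorname{HD}}
\def\Ad{\operatorname{Ad}}
\def\PGL{\operatorname{PGL}}
\def\dist{\operatorname{dist}}
\def\cx{\mathsf{c}}
\def\Cx{\mathsf{C}}
\def\cell{\mathbf{g}}
\def\cF{\mathcal{F}}
\def\cP{\mathcal{P}}
\def\cR{\mathcal{R}}
\def\cS{\mathcal{S}}
\def\cT{\mathcal{T}}
\def\cW{\mathcal{W}}
\def\cX{\mathcal{X}}
\def\cY{\mathcal{Y}}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\title[Multiplicities in the Markov spectrum]{Multiplicities in the Markov spectrum and intersections of Gauss--Cantor sets}
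\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
If two Gauss--Cantor sets have total dimension larger than one, then every intersection of one with a M\"obius image of the other is either stable or of box dimension zero. When both dimensions are at least $2/3$, the stable intersections have exactly the expected dimension for every irrational M\"obius map. We deduce the dimension of the set of sequences attaining any irrational Markov value $t\geq 9$, and a membership test for sums at precision $1/Q$ running in time $O(Q^\epsilon)$.
\end{abstract}

\maketitle

\section{Introduction}

To a sequence $\ua=(a_n)_{n\in\ZZ}$ of positive integers one attaches the numbers
\[
\lambda_n(\ua)=a_n+[0;a_{n+1},a_{n+2},\ldots]+[0;a_{n-1},a_{n-2},\ldots].
\]
The finite values of $\operatorname{M}(\ua)=\sup_n\lambda_n(\ua)$ form the \emph{Markov spectrum} $\mathbf M$, which records the minima of indefinite binary quadratic forms. The finite values of $\limsup_{n\to+\infty}\lambda_n(\ua)$ form the \emph{Lagrange spectrum} $\mathbf L$.

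Both spectra are governed by sums of Cantor sets. Let $E_N$ be the set of irrationals of $[0,1]$ with partial quotients at most $N$. Hall~\cite{Ha} showed that $E_4+E_4$ is an interval, so that $[6,\infty)\subset\mathbf L\subset\mathbf M$. Moreira~\cite{Mo} proved that the Hausdorff and box dimensions of
\[
K_t=\{[0;a_1,a_2,\ldots]:\operatorname{M}(\ua)\leq t\}
\]
have a common value $D(t)$, and that both spectra have dimension $\min\{1,2D(t)\}$ below $t$. Delecroix, Matheus and Moreira~\cite{DMM} approximated the spectra within $1/Q$ in time polynomial in $Q$, by running through all pairs of cylinders of $E_N$ of length about $1/Q$. One of their motivations was Berstein's conjecture that $[4.1,4.52]\subset\mathbf L$. See \cite{EMM,Ya} for recent progress on gaps and intervals in that region.

These works describe the image of $\lambda_0$. This article studies its fibers, one value at a time. The multiplicity of a Markov value $t$ is measured by the Hausdorff dimension of
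\[
\cF(t)=\{[0;a_1,a_2,\ldots]:\operatorname{M}(\ua)=\lambda_0(\ua)=t\}.
\]

\begin{theorem}\label{thm:markov}
For every irrational $t>3$ we have $\HD(\cF(t))\leq\max\{2D(t)-1,D(t)/2\}$. For every irrational $t\geq9$ we have
\[
\HD(\cF(t))=2D(t)-1.
\]
In contrast, $\HD(\cF(t))=D(t)$ for every integer $t\geq9$.
\end{theorem}

This follows from two statements about intersections. Given a finite set $B$ of at least two words, none a prefix of another, the \emph{Gauss--Cantor set} $K(B)$ consists of the numbers $[0;w_1,w_2,\ldots]$ with $w_i\in B$. An element of $G=\PGL_2(\RR)$ is \emph{rational} if it lies in $\PGL_2(\QQ)$, and \emph{irrational} otherwise.

\begin{theorem}\label{thm:dichotomy}
Let $K,K'$ be Gauss--Cantor sets with $\theta:=\HD(K)+\HD(K')-1>0$. There is an open set $\cS\subset G$ with the following properties.
\begin{enumerate}
\item[(a)] If $g\in\cS$ then $K\cap gK'\neq\emptyset$. If moreover $g$ is irrational, then $\HD(K\cap gK')\geq\theta$.
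\item[(b)] If $g\notin\cS$ and $\epsilon>0$, the points of $K$ within $1/Q$ of $gK'$ can be covered by $O(Q^\epsilon)$ intervals of length $1/Q$. The bound is uniform for $g$ in compact sets.
\item[(c)] $\cS$ is dense in $\{g:K\cap gK'\neq\emptyset\}$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:upper}
Let $K,K'\subset E_N$ be Gauss--Cantor sets, or compact sets invariant under the Gauss map, with upper box dimensions $\delta,\delta'$. For every irrational $g\in G$,
\[
\HD(K\cap gK')\leq\max\left\{\delta+\delta'-1,\ \tfrac12\min(\delta,\delta')\right\}.
\]
\end{theorem}

The two bounds match when $\delta,\delta'\geq2/3$. Since $\HD(E_3)>0.705$ (see~\cite{Je}), we obtain:

\begin{corollary}\label{cor:exact}
Let $N,N'\geq3$ and let $g$ be irrational. Either $E_N\cap gE_{N'}$ has box dimension zero, or its Hausdorff dimension equals $\HD(E_N)+\HD(E_{N'})-1$.
\end{corollary}

Theorem~\ref{thm:dichotomy} also shows that very few pairs of cylinders are needed to test one value. The next statement applies for instance to $E_2+E_2$.

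\begin{corollary}\label{cor:algo}
Let $K,K'$ be as in Theorem~\ref{thm:dichotomy} and let $\epsilon>0$. There is an algorithm which, given $Q$ and a rational $t$ with $O(\log Q)$ digits, runs in time $O(Q^\epsilon)$, accepts if $\dist(t,K+K')\leq1/Q$ and rejects if $\dist(t,K+K')\geq2/Q$.
\end{corollary}

\begin{remark}
We could not remove the second term in Theorem~\ref{thm:upper}, so Corollary~\ref{cor:exact} is not proved for $E_2\cap gE_2$. Our constants are ineffective. In particular we do not settle Berstein's conjecture.
\end{remark}

The closest earlier result is the theorem of Moreira and Yoccoz~\cite{MY} on stable intersections of \emph{generic} pairs of regular Cantor sets. Its proof perturbs the sets, so it says nothing about a given pair. For given pairs, Hochman and Shmerkin~\cite{HS} computed the dimension of sums, and Algom, Rodriguez Hertz and Wang~\cite{ARW} recently gave conditions for positive Lebesgue measure. These are statements about projections rather than individual fibers. Theorem~\ref{thm:upper} is an analogue of Furstenberg's conjecture~\cite{Fu} on $\times2$- and $\times3$-invariant sets, proved by Shmerkin~\cite{Sh} and Wu~\cite{Wu}. Here, however, both sets come from the same map, and the bound fails for rational maps such as the identity.

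Here is an outline of the proof. As in~\cite{MY}, zooming in at a point of $K\cap gK'$ produces a sequence of relative positions $g_n\in G$. We measure how much $g_n$ depends on the point by its Kolmogorov complexity, in the spirit of~\cite{LL}. If the intersection branches, then its branches must also merge, because the $g_n$ stay in a compact set. A projection theorem can therefore be applied in \emph{both} directions of time. This leaves two possibilities: either $g_n$ is spread over all three dimensions of $G$, or it is very close to a rational map. The use of nested projections comes from B\'enard and He~\cite{BH}, and the closing argument is modelled on Lindenstrauss and Mohammadi~\cite{LM}. In those works the directions of projection are drawn from a fixed measure. Here they are selected by the unknown intersection, and reversing time is what compensates for this. We then show that a spread-out orbit can be prolonged indefinitely, which yields a recurrent set in the sense of~\cite{MY}.

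Section~\ref{sec:prelim} sets up orbits and their complexities. Section~\ref{sec:proj} contains the projection estimates. Section~\ref{sec:rational} establishes the alternative above and proves Theorem~\ref{thm:upper}. Orbits are prolonged in Section~\ref{sec:prolong}, and Theorem~\ref{thm:dichotomy} is proved in Section~\ref{sec:stable}. Section~\ref{sec:appl} derives Theorem~\ref{thm:markov} and Corollary~\ref{cor:algo}.

\section{Preliminaries on renormalization}\label{sec:prelim}

Until the end of Section~\ref{sec:rational}, $K$ and $K'$ are as in Theorem~\ref{thm:upper} and $\theta=\delta+\delta'-1$. When $K=K(B)$, prefixes of its points are always taken in the set $B^*$ of concatenations of words of $B$, and likewise for $K'=K(B')$. Logarithms are in base $2$.

\subsection{Orbits}
For a word $u=(a_1,\ldots,a_j)$ put
\[
\gamma_u(z)=[0;a_1,\ldots,a_j+z]=\frac{p_{j-1}z+p_j}{q_{j-1}z+q_j},\qquad q(u)=q_j.
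\]
The \emph{size} of $u$ is $2\log q(u)$. It is additive up to $O(1)$, and at most $2^{\delta m+o(m)}$ words of size at most $m$ occur in $K$. Let $A_{\xi,m}(z)=\xi+2^{-m}z$. If $u$ has size $m+O(1)$, then
\begin{equation}\label{eq:affine}
\gamma_u=A_{\xi,m}\,c,\qquad\gamma_u^{-1}=A_{\xi^-,m}\,c^-,\qquad\text{where }\xi=\gamma_u(0),\quad \xi^-=-q_j/q_{j-1},
\end{equation}
and $c,c^-$ are bounded in $G$. For $s\leq m$, knowing $\xi$ (resp.\ $\xi^-$) within $2^{-s}$ is the same as knowing the prefix (resp.\ suffix) of $u$ of size $s$, up to $O(1)$ choices.

We view the Lie algebra of $G$ as the space of vector fields $X(z)\partial_z$ with $X$ a polynomial of degree at most $2$. Then
\begin{equation}\label{eq:Ad}
\Ad(A_{\xi,m}^{-1})X=2^mX(\xi)+X'(\xi)z+2^{-m-1}X''z^2 .
\end{equation}

Let $g$ lie in a compact set $\Omega$, and let $x\in K$, $y\in K'$ satisfy $|x-gy|\leq2^{-m}$. For $0\leq n\leq m$, let $u_n$ and $v_n$ be the shortest prefixes of $x$ and $y$ of sizes at least $n$ and $n+\log|g'(y)|$. The maps
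\[
g_n=\gamma_{u_n}^{-1}\,g\,\gamma_{v_n},
\]
together with these words, form an \emph{orbit of length $m$}. Segments of orbits are also called orbits. By~\eqref{eq:affine} and Taylor's formula for $g$ at $y$, the $g_n$ are bounded. For $n\geq n(\Omega)$ they lie in the interior of a compact set $\Omega_0$ depending only on $K$ and $K'$. We take $\Omega_0$ to be a finite union of rational boxes in charts.

For $n\leq n'$ we have $g_{n'}=\alpha^{-1}g_n\beta$, where $\alpha,\beta$ are the maps of the two words read between times $n$ and $n'$. The identity
\[
\alpha^{-1}\exp(X)g_n\beta=\exp(\Ad(\alpha^{-1})X)\,g_{n'},
\]
together with \eqref{eq:affine}, \eqref{eq:Ad} and the discreteness of $\PGL_2(\ZZ)$, gives the following facts.
\begin{itemize}
\item[(O1)] Given $(\alpha,\beta)$, if one of $g_n,g_{n'}$ is known within $2^{-k}$, then the other is known within $O(2^{n'-n-k})$.
\item[(O2)] If $g_n$ or $g_{n'}$ is known within $2^{n-n'}$, then each of $\alpha,\beta$ determines the other up to $O(1)$ choices.
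\item[(O3)] $|\alpha(0)-g_n\beta(0)|\ll2^{n-n'}$ when $n'-n$ is large.
\end{itemize}

\subsection{Limit orbits}
Fix a non-principal ultrafilter $\omega$. A \emph{limit orbit of length $T$} consists of scales $L_i\to\infty$, oracles, and orbits of length $TL_i+o(L_i)$ in a fixed compact set. We drop the index $i$. Limits and $o(L)$ are taken along $\omega$, and assertions are meant for $\omega$-almost every $i$.

Let $\Cx$ be Kolmogorov complexity relative to the oracle, and $\Cx_0$ the complexity without oracle. For objects $a,b$ of $O(L)$ bits put $\cx(a\mid b)=\lim\Cx(a\mid b)/L$, and define $\cx_0$ in the same way. We say that $b$ \emph{determines} $a$ if $\cx(a\mid b)=0$. We use three standard facts~\cite{LV}.
\begin{itemize}
\item[(C1)] $\cx(a,a'\mid b)=\cx(a\mid b)+\cx(a'\mid a,b)$, and extra conditions do not increase $\cx$.
\item[(C2)] If $a$ lies in a set of at most $2^{sL+o(L)}$ elements that can be enumerated from $b$, the oracle and $o(L)$ further bits, then $\cx(a\mid b)\leq s$.
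\item[(C3)] Every set of at least $2^{sL-o(L)}$ elements contains some $a$ with $\cx(a\mid b)\geq s$.
\end{itemize}
The oracle always contains $\delta$, $\delta'$, the words occurring in $K$ and $K'$, and the function $\Cx_0$. If it also contains $g$, the limit orbit is \emph{based}.

Fix dyadic grids in charts of $G$. Let $\cell(n,k)$ be the cell of mesh $2^{-kL}$ containing $g_{nL}$; we omit integer parts. For $I=[n,n']$ let $W(I)$ be the pair of words read between times $nL$ and $n'L$. Put
\[
\Phi(n,k)=\cx(\cell(n,k)),\qquad F^+(I,k)=\cx(W(I)\mid\cell(n,k)),\qquad F^-(I,k)=\cx(W(I)\mid\cell(n',k)).
\]
We have $\Phi(n,0)=0$, $0\leq\partial_k\Phi\leq3$ and $F^\pm(I,k)\leq2|I|$. By (O1) these functions are Lipschitz, and so are their finite versions up to $O(\log L/L)$. The convergence is therefore locally uniform. By a diagonal choice of indices, a limit of rescaled segments of limit orbits is again a limit orbit.

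If $I$ is partitioned into intervals $I_j$ and $k_j\leq k-|I|$, then (C1) and (O1) give
\begin{equation}\label{eq:subadd}
F^\pm(I,k)\leq\sum_jF^\pm(I_j,k_j).
\end{equation}

\begin{lemma}\label{lem:rates}
The limits $\chi^\pm(n)=\lim_{\ell\to0}F^\pm([n,n+\ell],\sqrt\ell)/\ell$ exist for almost every $n$, and
\[
F^\pm(I,k)\leq\int_I\chi^\pm\quad\text{for }k>|I|,\qquad\qquad\cx(W(I))\leq\int_I(1+\chi^+).
\]
\end{lemma}

\begin{proof}
Define $\chi^\pm$ as lower limits. By Vitali's covering theorem, $I$ is covered up to measure $\epsilon$ by finitely many disjoint, arbitrarily short intervals $J$ with $F^\pm(J,\sqrt{|J|})\leq\int_J\chi^\pm+\epsilon|J|$. So~\eqref{eq:subadd} gives the first inequality. This in turn shows that the limits exist at Lebesgue points.

For the second inequality, cut $I$ into intervals $I_j=[n_j,n_{j+1}]$ of length $\sigma$ and describe successively $\cell(n_0,2\sigma)$, $W(I_0)$, $\cell(n_1,2\sigma)$, $W(I_1)$, and so on. The first cell costs at most $6\sigma$, and $W(I_j)$ costs at most $\int_{I_j}\chi^+$. Each later cell costs at most $\sigma$, because by~\eqref{eq:Ad} the image of a cell meets $O(2^{\sigma L})$ cells. Let $\sigma\to0$.
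\end{proof}

For a based limit orbit put $\psi(n)=\cx(W([0,n]))$. Since $W([0,n])$ determines every $\cell(n,k)$, we have $\int_I\psi'\leq F^+(I,k)$ for all $k$. Together with (O2) this gives
\begin{equation}\label{eq:psi}
0\leq\psi'\leq\min(\chi^+,\delta,\delta')\quad\text{almost everywhere.}
\end{equation}

\section{Projections and growth of complexity}\label{sec:proj}

This section shows that branching prevents $\Phi$ from decreasing too fast. We use the following theorem of He~\cite[Theorem 1]{He}, which extends Bourgain's~\cite{Bo}. Here $|\cdot|_\Delta$ is the covering number at scale $\Delta$, and $|V\wedge U|$ is the volume spanned by orthonormal bases of $V$ and $U$.

\begin{theorem}[He]\label{thm:He}
Let $i\in\{1,2\}$, $0<d<3$ and $\kappa>0$. There is $\epsilon>0$ such that the following holds for small $\Delta$. Let $\cX$ be a subset of the unit ball of $\RR^3$ with $|\cX|_\Delta\geq\Delta^{-d+\epsilon}$, and let $\mu$ be a probability measure on $i$-dimensional subspaces. Assume that for all $\varrho\geq\Delta$, all $x$ and all $(3-i)$-dimensional subspaces $U$,
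\[
|\cX\cap B(x,\varrho)|_\Delta\leq\Delta^{-\epsilon}\varrho^\kappa|\cX|_\Delta,\qquad\mu\{V:|V\wedge U|\leq\varrho\}\leq\Delta^{-\epsilon}\varrho^\kappa.
\]
Then, for $V$ outside a set of measure at most $\Delta^\epsilon$, every $\cX'\subset\cX$ with $|\cX'|_\Delta\geq\Delta^\epsilon|\cX|_\Delta$ has an orthogonal projection to $V$ with covering number at least $\Delta^{-id/3-\epsilon}$.
\end{theorem}

For a quadratic polynomial $X$ put $\pi^1_\xi X=X(\xi)$ and $\pi^2_\xi X=(X(\xi),X'(\xi))$. We write $[\,\cdot\,]_s$ for the dyadic approximation within $2^{-sL}$.

\begin{lemma}\label{lem:proj}
Given $0<d<3$ and $\kappa>0$, there are $\epsilon,\eta>0$ with the following property. Let $X$ and $\xi$ be bounded, and suppose that for $0\leq s\leq\ell$,
\[
|\cx([X]_s\mid b)-ds|\leq\eta\ell,\qquad|\cx([\xi]_s\mid b)-\kappa s|\leq\eta\ell,\qquad\cx([X]_\ell,[\xi]_\ell\mid b)\geq(d+\kappa-\eta)\ell.
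\]
Then $\cx([\pi^i_\xi X]_\ell\mid[\xi]_\ell,b)\geq(id/3+\epsilon)\ell$ for $i=1,2$.
\end{lemma}

\begin{proof}
Let $m=\ell L$, $\Delta=2^{-m}$, and let $\tau\ell$ be the quantity to be bounded. Let $\cX$ be the set of bounded points of the $\Delta$-grid whose complexity, given $b$ and their first $j$ binary digits, is at most $d(m-j)+3\eta m$ for every $0\leq j\leq m$. It has $O(2^{d(m-j)+3\eta m})$ points in each cube of side $2^{-j}$. It is enumerable and contains $[X]_\ell$, so $|\cX|\geq2^{(d-2\eta)m}$ by (C2). Define a set $\cY\ni[\xi]_\ell$ in the same way with exponent $\kappa$.

Consider the pairs $(Y,\zeta)\in\cX\times\cY$ with $\Cx([\pi^i_\zeta Y]_\ell\mid\zeta,b)\leq(\tau+\eta)m$. By (C2) there are at least $2^{(d+\kappa-2\eta)m}\geq\Delta^{9\eta}|\cX||\cY|$ of them. Hence a proportion at least $\Delta^{10\eta}$ of the $\zeta\in\cY$ is paired with at least $\Delta^{10\eta}|\cX|$ points. The projection $\pi^i_\zeta$ of these points has covering number $O(\Delta^{-\tau-\eta})$.

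Up to a bounded linear isomorphism, $\pi^i_\zeta$ is the orthogonal projection to a subspace $V_\zeta$. This is the line through $(1,\zeta,\zeta^2)$ or the plane orthogonal to $(\zeta^2,-2\zeta,1)$. So $|V_\zeta\wedge U|$ is comparable to the modulus of a quadratic polynomial in $\zeta$ of norm one. The set where it is at most $\varrho$ lies in two intervals of length $O(\sqrt\varrho)$. Thus Theorem~\ref{thm:He} applies to the uniform measure on $\cY$, with exponent $\min(d,\kappa/2)$. If $\epsilon_0$ is its constant and $10\eta<\epsilon_0$, we get $\tau+\eta\geq id/3+\epsilon_0$.
\end{proof}

We also need an elementary bound. If $b$ determines $\xi$, then
\begin{equation}\label{eq:elem}
\cx([\pi^i_\xi X]_\ell\mid b)\geq\int_0^\ell\big(\partial_s\cx([X]_s\mid b)-3+i\big)^+ds.
\end{equation}
Indeed, the increment of the left side over $[s,s+\sigma]$ is at least $\cx([\pi^i_\xi X]_{s+\sigma}\mid[X]_s,b)$, which is at least $\cx([X]_{s+\sigma}\mid[X]_s,b)-(3-i)\sigma$.

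Now let $I=[n,n+\ell]$ and $k\geq4\ell$. Let $(\alpha,\beta)$ be the maps of $W=W(I)$ and put $\xi=\alpha(0)$. With $\hat g$ the center of $\cell(n,k-\ell)$, write
\[
g_{nL}=\exp(2^{-(k-\ell)L}X)\,\hat g,\qquad X=[X]_\ell+2^{-\ell L}Y,
\]
where $X$ and $Y$ are bounded. The pair $(\cell(n+\ell,k),W)$ determines $\hat g$ by (O1). It then determines $\Ad(\alpha^{-1})X$ within $2^{-\ell L}$. By~\eqref{eq:Ad}, it determines $X'(\xi)$ within $2^{-\ell L}$ and $X(\xi)$ within $2^{-2\ell L}$. Therefore (C1) gives
\begin{equation}\label{eq:step}
\begin{split}
\Phi(n+\ell,k)+F^-(I,k)\geq{}&\Phi(n,k-\ell)+F^+(I,k-\ell)\\
&+\cx([\pi^2_\xi X]_\ell\mid W,\cell(n,k-\ell))+\cx([\pi^1_\xi Y]_\ell\mid W,\cell(n,k)).
\end{split}
\end{equation}

\begin{lemma}\label{lem:diff}
Let $\kappa>0$. Suppose that $F^+(I,k)=\kappa|I|$ and $F^-(I,k)\leq\kappa'|I|$ for all subintervals $I$ of an interval $J$ and all $k>|I|$. Then at each interior point of $J\times(0,\infty)$ where $\Phi$ is differentiable,
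\[
\partial_n\Phi\geq\kappa-\kappa',
\]
with strict inequality if $0<\partial_k\Phi<3$. The same holds with $F^+$ and $F^-$ exchanged and $-\partial_n\Phi$ in place of $\partial_n\Phi$.
\end{lemma}

\begin{proof}
Let $d=\partial_k\Phi(n,k)$ and let $\ell\to0$ in~\eqref{eq:step}. Given $\cell(n,k-\ell)$, the data $[X]_s$ and $\cell(n,k-\ell+s)$ determine each other. So do $[\xi]_s$ and $W([n,n+s])$, by (O2). Since $F^+$ does not depend on its second argument, (C1) shows that conditioning on $W$ does not change the increments of $\Phi(n,\cdot)$ on $[k-\ell,k+\ell]$.

If $0<d<3$, Lemma~\ref{lem:proj} therefore applies to $X$ with $b=\cell(n,k-\ell)$ and to $Y$ with $b=\cell(n,k)$. The last two terms of~\eqref{eq:step} then add up to at least $(d+2\epsilon)\ell$. If $d\in\{0,3\}$, they add up to at least $d\ell-o(\ell)$ by~\eqref{eq:elem}. This proves the first assertion. For the second, reverse time and use $\xi^-$ from~\eqref{eq:affine} in place of $\xi$.
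\end{proof}

\section{Rational maps and the upper bound}\label{sec:rational}

The \emph{height} $H(r)$ of a rational map $r$ is the absolute determinant of its primitive integer matrix. It is invariant under multiplication by $\PGL_2(\ZZ)$ on both sides. In a compact set, maps of height at most $H$ have entries $O(\sqrt H)$. Hence there are $O(H^2)$ of them, at mutual distances $\gg1/H$.

Let $\rho(n)$ be the supremum of $0$ and of those $s$ for which $g_{nL}$ is within $2^{-sL}$ of a rational map of height $2^{o(L)}$. Let $\rho^*(n)$ be the supremum of $1$ and of those $s$ for which this holds with height at most $2^L$. When $\rho(n)>0$ (resp.\ $\rho^*(n)>1$), that rational map is unique. Transporting it along the orbit shows that $\rho$ and $\rho^*$ are $1$-Lipschitz or identically infinite.

\begin{lemma}\label{lem:leave}
For a based limit orbit with $\rho$ finite, $\rho'=-1$ almost everywhere on $\{\rho>0,\ \psi'>0\}$. If $\rho^*$ is finite, its derivative is $-1$ almost everywhere on $\{\rho^*>1,\ \psi'>0\}$.
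\end{lemma}

\begin{proof}
Let $n$ be such a time and write $g_{nL}=\exp(X)r$, with $r$ the nearby rational map. The past $W([0,n])$ determines $r$, so it allows us to compute $X$. Let $\alpha$ be the map read in $K$ on $[n,n+\ell]$, and let $0<s\leq\ell$. The set $\{z\in[0,1]:|X(z)|<2^{-2sL}\|X\|\}$ lies in two intervals of length $O(2^{-sL})$. If it contained $\alpha(0)$ we would have $\psi(n+s)=\psi(n)$, which is false. By~\eqref{eq:Ad}, $\|\Ad(\alpha^{-1})X\|=2^{\ell L+o(L)}\|X\|$. So the function in question decreases by exactly $\ell$ when $\ell$ is small.
\end{proof}

The next statement is the heart of the article.

\begin{proposition}\label{prop:core}
For a based limit orbit, almost every $n$ with $\psi'(n)>0$ and $\rho(n)=0$ satisfies
\[
\limsup_{k\to0}\frac{\Phi(n,k)}k=3\qquad\text{and}\qquad\chi^-(n)=\chi^+(n)\leq\theta.
\]
\end{proposition}

\begin{proof}
Let $n$ be such a time which is a Lebesgue point of $\chi^\pm$. Write $\chi^\pm=\chi^\pm(n)$, so that $\chi^+>0$. Given $\ell_j\to0$, rescale the segments $[n,n+\ell_j]$ to length $1$. This produces a limit orbit, called a \emph{blow-up}, with
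\[
\tilde\Phi(s,k)=\lim_j\Phi(n+s\ell_j,k\ell_j)/\ell_j
\]
and similarly for $\tilde F^\pm$. Lemma~\ref{lem:rates} gives $\tilde F^\pm(I,k)\leq\chi^\pm|I|$ for $k>|I|$, and $\tilde F^\pm([0,1],k)\geq\chi^\pm$ for all $k$. By~\eqref{eq:subadd}, $\tilde F^\pm(I,k)=\chi^\pm|I|$ whenever $k>|I|$.

\textbf{The shape of blow-ups.} Lemma~\ref{lem:diff} gives $\partial_s\tilde\Phi\geq\chi^+-\chi^-$ almost everywhere. As $0\leq\tilde\Phi\leq3k$, letting $k\to0$ yields $\chi^-\geq\chi^+>0$. So the time-reversed lemma applies too, and $\partial_s\tilde\Phi=\chi^+-\chi^-$ almost everywhere. Letting $k\to0$ again, we find that $\chi^+=\chi^-$ and that $\tilde\Phi$ is a function $\phi(k)$ of $k$ alone. The strict inequality in Lemma~\ref{lem:diff} forces $\phi'\in\{0,3\}$ almost everywhere. Now \eqref{eq:step} and \eqref{eq:elem} give, for $\ell\leq\min(1,k/4)$,
\[
\phi(k)\geq\phi(k-\ell)+\tfrac23\big(\phi(k)-\phi(k-\ell)\big)+\tfrac13\big(\phi(k+\ell)-\phi(k)\big).
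\]
Hence $\phi$ is concave, and $\phi(k)=3\min(k,k_0)$ for some $k_0\in[0,\infty]$.

Suppose that $k_0>0$ for some blow-up. Then the upper limit in the statement is $3$. In this blow-up take $|I|<k<k_0$. The pair formed by $W(I)$ and the initial cell of mesh $2^{-kL}$ has complexity $3k+\chi^+|I|$. By (O3), it also has complexity at most $(\delta+\delta')|I|+3k-|I|$. So $\chi^+\leq\theta$, as required.

\textbf{Closing.} It remains to show that $\rho(n)>0$ if all blow-ups have $\phi=0$. Let $k$ be small and $\ell=k/C$, with $C$ a large absolute constant. Put $b=(\cell(n,k),\cell(n+\ell,k))$, so that $\cx(b)=o(k)$ as $k\to0$. Let $\hat g,\hat g'$ be the centers of these cells. Call \emph{link} a pair $(\tilde\alpha,\tilde\beta)$ of maps of words of size $\ell L+O(1)$ such that $\tilde\alpha^{-1}\hat g\tilde\beta$ is within $2^{-(k-2\ell)L}$ of $\hat g'$. The pair $(\alpha,\beta)$ read on $[n,n+\ell]$ is a link. Let $(\alpha_0,\beta_0)$ be the first link in an enumeration; it is determined by $b$.

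Since $\psi'(n)>0$ and $\cx(b)=o(k)$, the words read on the first third and on the last third of $[n,n+\ell]$ both have positive complexity given $b$. Write $\xi=p_j/q_j$ and $\sigma=q_{j-1}/q_j$ for $\alpha$, and $\xi_0,\sigma_0$ for $\alpha_0$. By (O2), both $|\xi-\xi_0|$ and $|\sigma-\sigma_0|$ exceed $2^{-\ell L/3}$. If $q,q^0\asymp2^{\ell L/2}$ are the two denominators, a direct computation gives
\[
|\operatorname{tr}(\alpha\alpha_0^{-1})|=q\,q^0\,|\xi-\xi_0|\,|\sigma-\sigma_0|+O(1).
\]
So $U=\alpha\alpha_0^{-1}$ is hyperbolic, and its centralizer in $\operatorname{GL}_2(\ZZ)$ has only $O(L)$ elements of norm $2^{O(L)}$. By (C2) and (O2), exponentially many $\tilde\alpha$ occur in links. We can thus choose a link for which $U'=\tilde\alpha\alpha_0^{-1}$ does not commute with $U$.

Put $V=\pm\beta\beta_0^{-1}$ and $V'=\pm\tilde\beta\beta_0^{-1}$, and represent $\hat g$ by a matrix of determinant $\pm1$. For suitable signs, the integral linear map
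\[
\Lambda(Z)=(UZ-ZV,\ U'Z-ZV')
\]
on $2\times2$ matrices satisfies $\|\Lambda\|\leq2^{O(\ell L)}$ and $\|\Lambda(\hat g)\|\leq2^{-kL+O(\ell L)}$. Being integral, $\Lambda$ has nonzero singular values at least $2^{-O(\ell L)}$. So $\hat g$ is within $2^{-kL+O(\ell L)}$ of some $Z_0\in\ker\Lambda$, and $Z_0$ is invertible. Only scalars commute with both $U$ and $U'$, so $\ker\Lambda=\RR Z_0$. This line is spanned by an integer matrix of norm $2^{O(\ell L)}$.

For $C$ large we have found, for every small $k$, a rational map $r_k$ of height at most $2^{kL/10}$ within $2^{-kL/2}$ of $g_{nL}$. By the separation of rational maps, $r_k=r_{k/2}=r_{k/4}=\cdots$. Hence $H(r_k)=2^{o(L)}$ and $\rho(n)\geq k/2$.
\end{proof}

\begin{lemma}\label{lem:half}
Let $g$ be irrational and $\epsilon>0$. There are scales $L_i$ such that every limit orbit of length $1$ based at $g$ with these scales satisfies
\[
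|\{\rho>0,\ \psi'>0\}|\leq\tfrac12\big(|\{\rho>0\}|+\epsilon\big).
\]
\end{lemma}

\begin{proof}
Let $r_L$ have least height among the rational maps within $2^{-\epsilon L}$ of $g$. If $\log H(r_L)/L\to0$ as $L\to\infty$, then $r_L=r_{L+1}$ for large $L$, and $g$ is rational. So this ratio is bounded below along some sequence $L_i$, and then $\rho(0)\leq\epsilon$. Let $p_0$ and $p$ be the measures on the left and on the right of the statement. By Lemma~\ref{lem:leave}, $-\epsilon\leq\rho(1)-\rho(0)\leq-p_0+(p-p_0)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Fix an oracle containing $g$ and let $0<s<\HD(K\cap gK')$. The points $x$ with $\Cx(u_m)<sm$ for infinitely many $m$ form a set of dimension at most $s$. Take $x\in K\cap gK'$ outside this set. Its orbit, at the scales of Lemma~\ref{lem:half}, has $\psi(1)\geq s$. With $p=|\{\rho>0\}|$, Proposition~\ref{prop:core} and~\eqref{eq:psi} give
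\[
s\leq\int_0^1\psi'\leq(1-p)\max(\theta,0)+\tfrac12(p+\epsilon)\min(\delta,\delta').
\]
Since $s$ and $\epsilon$ are arbitrary, the theorem follows.
\end{proof}

\section{Prolongation of orbits}\label{sec:prolong}

In this section and the next, $K=K(B)$, $K'=K(B')$, $\theta>0$, and all limit orbits are based. Call $u\in B^*$ \emph{$m$-minimal} if it has size at least $m$ and no shorter prefix in $B^*$ does. Let $\cP_m\subset B^*\times B'^*$ be the set of pairs of $m$-minimal words. By bounded distortion, $|\cP_m|\asymp2^{(1+\theta)m}$. A pair $(u,v)$ of words of size $m+O(1)$ is \emph{$C$-alive} for $g$ if $|\gamma_u(0)-g\gamma_v(0)|<C2^{-m}$. Such a pair defines an orbit of length $m-O(1)$. We freely add or remove $O(1)$ letters at the ends of words, since this changes no limit complexity.

On an interval $J$ where $\rho>|J|$, one word determines the other without any oracle, by (O2). Exhausting the open set $\{\rho>0\}$ by such intervals, we get
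\begin{equation}\label{eq:typical}
\cx_0(W(I))\leq(1+\theta)|I|-\delta'\,|I\cap\{\rho>0\}|.
\end{equation}
We call $I$ \emph{typical} if $\cx_0(W(I))=(1+\theta)|I|$. On a typical interval $\rho=0$, so $\psi'\leq\theta$ by Proposition~\ref{prop:core}. We call $I$ \emph{good} if it is typical and $\psi'=\theta$ almost everywhere on it. Both properties pass to subintervals.

\begin{lemma}\label{lem:continue}
Let $0<\kappa\leq\theta$, $\eta=\kappa/10$ and $I=[n,n+\ell]$. Suppose that, for $0\leq s\leq\ell$,
\[
\Phi(n,2\ell)\geq(6-\eta)\ell,\quad F^+(I,2\ell)\geq(\kappa-\eta)\ell,\quad\cx(W([n+s,n+\ell]))\leq(1+\kappa)(\ell-s)+\eta\ell.
\]
Then the limit orbit can be modified after time $n$ so that $[n+\ell,n+2\ell]$ is good. If $I$ is good and $\kappa=\theta$, this can be done keeping $I$ good.
\end{lemma}

\begin{proof}
Let $m=\ell L$. In the general case, let $\cW$ consist of the pairs of $\cP_m$ whose complexity, given their prefix in $\cP_j$, is at most $(1+\kappa)(m-j)+2\eta m$ for all $j\leq m$. In the good case, let $\cW$ consist of the pairs with $\Cx_0\geq\Cx_0(W(I))$. In both cases $W(I)\in\cW$. Let $\cT$ be the half of $\cP_m$ on which $\Cx_0$ is largest.

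For $(u,v)\in\cW$ and $(u',v')\in\cT$, spread the mass $2^{-(1+\kappa)m}/|\cT|$ uniformly on the square of side $2^{-2m}$ centered at $(\gamma_{uu'}(0),\gamma_{vv'}(0))$. The resulting measure $\nu$ gives mass $O(2^{2\eta m}\varrho^{1+\kappa})$ to each disc of radius $\varrho$. For an even bump function $\varphi\geq0$ and $h\in G$ put
\[
f_j(h)=2^j\int\varphi\big(2^j(x-hy)\big)\,d\nu(x,y).
\]
We claim that on every compact set $\Omega$,
\begin{equation}\label{eq:L2}
\int_\Omega|f_m-f_{2m}|^2\,dh\ll2^{(4\eta-\kappa)m}.
\end{equation}
The argument is Kaufman's~\cite{Ka}. Write $h(y)=aR(y)+b$, with $R$ a rotation, $|a|\asymp1$ and $b$ bounded. Only points with $R(y)$ bounded contribute. Let $\nu_R$ be the image of that part of $\nu$ under $(x,y)\mapsto(x,R(y))$. It obeys the same bound on discs, so $\int_{|\zeta|\leq P}|\widehat{\nu_R}|^2\ll2^{4\eta m}P^{1-\kappa}$ for all $P>0$. Apply Plancherel's theorem in $b$ and make the change of variables $\zeta=(\xi,-a\xi)$. For fixed $R$ the integral is then
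\[
\ll\int_{\RR^2}|\widehat{\nu_R}(\zeta)|^2\,|\zeta|^{-1}\min(1,2^{-m}|\zeta|)^2\,d\zeta,
\]
and a dyadic decomposition gives~\eqref{eq:L2}.

Consider a cell of mesh $2^{-2m}$. Let $M_1$ count the pairs of $\cW$ that are $C_1$-alive for its center, and let $M_2$ count the pairs $(uu',vv')$ as above that are $C_2$-alive. Choose $C_1$ large, then $\varphi$ equal to $1$ on a long interval, then $C_2$ large. Each pair counted by $M_2$ then extends one counted by $M_1$, and throughout the cell
\[
f_m\geq2^{-\kappa m}M_1,\qquad f_{2m}\ll2^{-(\kappa+\theta)m}M_2.
\]
With $c>0$ small, call the cell \emph{bad} if $M_1\geq2^{(\kappa-2\eta)m}$ and $M_2<c\,2^{\theta m}M_1$. On a bad cell $f_m-f_{2m}\geq2^{-2\eta m-1}$. By~\eqref{eq:L2} there are $O(2^{(6-2\eta)m})$ bad cells. So, by (C2), $\cell(n,2\ell)$ belongs to no enumerable family of bad cells. Also by (C2), this cell has $M_1\geq2^{F^+(I,2\ell)L-o(L)}\geq2^{(\kappa-2\eta)m}$.

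In the general case, consider the cells with $M_1\geq2^{(\kappa-2\eta)m}$ for which no pair of $\cP_m$ has $c\,2^{\theta m}$ or more $C_2$-alive continuations by elements of $\cT$. They are bad, and they form an enumerable family. Hence some pair has that many continuations for $\cell(n,2\ell)$. Follow this pair, and then the continuation of largest complexity given the past. The interval $[n+\ell,n+2\ell]$ is typical, and $\psi$ grows on it by at least $\theta\ell$. So it is good.

In the good case, the oracle decides whether a cell is bad. So $\cell(n,2\ell)$ is not bad, and $M_2\geq2^{2\theta m-o(m)}$. Among these $M_2$ pairs follow the one of largest complexity given the past. Both $I$ and $[n+\ell,n+2\ell]$ are typical, and $\psi$ grows by at least $2\theta\ell$ in total. So both are good.
\end{proof}

A limit orbit is \emph{free} on $J$ if $\psi'>0$ and $\rho=0$ on a subset of $J$ of positive measure. A map $g$ is \emph{$M$-Diophantine} if its distance to each rational map of height at most $2^M$ exceeds $2^{-3M}$.

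\begin{proposition}\label{prop:prolong}
Consider a limit orbit which is free on an interval $J$.
\begin{enumerate}
\item[(a)] There is an interval $[n,n+2\ell]\subset J$ and a modification after time $n$ for which $[n+\ell,n+2\ell]$ is good and $g_{(n+\ell)L}$ is $\ell L$-Diophantine.
\item[(b)] For every $T>\sup J$ there is a modification of length $T$ with $\psi'=\theta$ almost everywhere on $[\sup J,T]$.
\end{enumerate}
\end{proposition}

\begin{proof}
(a) Choose a Lebesgue point $n$ of $\chi^+$ in the interior of $J$ to which Proposition~\ref{prop:core} applies, and put $\kappa=\chi^+(n)\in(0,\theta]$. The first hypothesis of Lemma~\ref{lem:continue} holds for arbitrarily small $\ell$. The other two hold for all small $\ell$, by Lemma~\ref{lem:rates}. So that lemma provides the modification. If $g_{(n+\ell)L}$ were not $\ell L$-Diophantine, then $g_{nL}$ would be within $O(2^{-2\ell L})$ of one of $O(2^{2\ell L})$ rational maps. This would give $\Phi(n,2\ell)\leq2\ell$, a contradiction.

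(b) By (a) we may assume that $J$ contains a good interval. By Proposition~\ref{prop:core}, it contains a good interval $[n,n+\ell]$ with $\Phi(n,2\ell)\geq(6-\theta/10)\ell$. Lemma~\ref{lem:continue} makes both $[n,n+\ell]$ and $[n+\ell,n+2\ell]$ good. On good intervals, $\theta=\psi'\leq\chi^+=\chi^-\leq\theta$ almost everywhere. Thus $F^+(I,k)=\theta|I|$ and $F^-(I,k)\leq\theta|I|$ there, for $k>|I|$. By Lemma~\ref{lem:diff}, $\Phi$ is non-decreasing in time. Hence $\Phi(n+\ell,2\ell)\geq(6-\theta/10)\ell$, and we can repeat the step with the same $\ell$ until time $T$.
\end{proof}

\section{A recurrent set and stable intersections}\label{sec:stable}

A \emph{descendant} of $g$ is a map $h=\gamma_u^{-1}g\gamma_v$ with $u\in B^*$ and $v\in B'^*$. Note that $\gamma_u(K\cap hK')\subset K\cap gK'$. For $0<\epsilon<\theta$, let $\cS_\epsilon$ be the open set of maps having a neighborhood in which every irrational $h$ satisfies $\HD(K\cap hK')\geq\theta-\epsilon$. If a descendant of $g$ lies in $\cS_\epsilon$, then so does $g$.

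Fix $C_0$ such that, whenever $g\in\Omega_0$, $m$ is large and $|x-gy|\leq2^{-m}$, the prefix of $(x,y)$ in $\cP_m$ is $C_0$-alive. Call $g$ \emph{$m$-rich} if at least $2^{\theta m/2}$ pairs of $\cP_m$ with $\Cx_0\geq(1+\theta-\theta\delta'/4)m$ are $C_0$-alive for $g$. This notion connects finite orbits and limit orbits in both directions.
\begin{itemize}
\item If $[n,n+\ell]$ is good and $n>0$, then $g_{nL}$ is $(\ell L/2)$-rich, by (C2).
\item A sequence of $L$-rich maps of $\Omega_0$ is the base of a free limit orbit of length $1$. Indeed, (C3) gives an orbit with $\psi(1)\geq\theta/2$, while $|\{\rho>0\}|\leq\theta/4$ by~\eqref{eq:typical} and $\psi'\leq1$.
\end{itemize}
Let $\cR(A,M)$ be the open set of interior points of $\Omega_0$ that are $M$-Diophantine and $m$-rich for some $m\in[M/A,M]$.

\begin{lemma}\label{lem:recurrent}
Given $\epsilon>0$, there are $A\geq3$ and $T$ such that the following holds for all large $M$. For each $g\in\cR(A,M)$ there is $j\in[M,(T+1)M]$ such that at least $2^{(\theta-\epsilon)j}$ distinct $j$-minimal words $u$ occur in descendants $\gamma_u^{-1}g\gamma_v\in\cR(A,M)$.
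\end{lemma}

\begin{proof}
Take $T\geq5$ with $\theta(T-1)>(\theta-\epsilon)(T+1)$, and suppose that no $A$ works. For fixed $A$, a sequence of counterexamples with $L=M\to\infty$ is the base of a free limit orbit of length between $1/A$ and $1$. By Proposition~\ref{prop:prolong}(b) we may arrange that $\psi'=\theta$ on $[1,T+1]$. A diagonal choice gives a limit orbit with the same property, based at counterexamples, with $A\to\infty$ and $A\leq L=M$.

The Diophantine condition gives $\rho(0),\rho^*(0)\leq3$. By Lemma~\ref{lem:leave}, $\rho=0$ and $\rho^*=1$ on $[5,T+1]$. So the orbit is free on $[T,T+1]$. Apply Proposition~\ref{prop:prolong}(a) there and put $j=(n+\ell)L$. The map $g_j$ is $(\ell M/2)$-rich. It is $M$-Diophantine because $\rho^*(n+\ell)\leq1+\ell<3$. As $A\to\infty$, we get $g_j\in\cR(A,M)$.

The $j$-minimal words in the statement can be enumerated from the oracle and $A,M,j$. One of them is $u_j$, and by (O2) its complexity is $\psi(n+\ell)\geq\theta(T-1)$. By (C2) there are more than $2^{(\theta-\epsilon)j}$ such words, a contradiction.
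\end{proof}

\begin{proposition}\label{prop:free}
The base of a free limit orbit lies in $\cS_\epsilon$ for $\omega$-almost every index.
\end{proposition}

\begin{proof}
Apply Lemma~\ref{lem:recurrent} with $\epsilon/2$, and iterate it from some $h\in\cR(A,M)$. This produces a tree of nested cylinders of $K$. The corresponding descendants are bounded, so every branch converges to a point of $K\cap hK'$, as in (O3). Distribute mass equally among children. Each step multiplies mass by at most $2^{-(\theta-\epsilon/2)j}$ and length by $2^{-j+O(1)}$, with $M\leq j\leq(T+1)M$. For large $M$ the mass distribution principle gives $\HD(K\cap hK')\geq\theta-\epsilon$. Hence $\cR(A,M)\subset\cS_\epsilon$. By Proposition~\ref{prop:prolong}(a), the base of a free limit orbit has a descendant in $\cR(A,\ell L)$.
\end{proof}

\begin{lemma}\label{lem:dense}
Let $(P_s)$ be a one-parameter parabolic group whose fixed point lies outside $K\cup gK'$. If $K\cap P_{s_0}gK'\neq\emptyset$, then $P_sg\in\cS_\epsilon$ for some $s$ arbitrarily close to $s_0$.
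\end{lemma}

\begin{proof}
Use a coordinate $w$ in which $P_s$ is the translation by $s$, and put $w$ and $g$ in the oracle. Fix small cylinders of $K$ and $K'$ on which $w(x)-w(gy)$ is close to $s_0$. Continue them by a pair of $\cP_L$ of complexity $1+\theta$, and take $(x,y)$ in the resulting cylinders. Let $s$ be the multiple of $2^{-L}$ nearest to $w(x)-w(gy)$, and add $s$ to the oracle. We obtain a limit orbit based at $P_sg$ for which $[0,1]$ is typical and $\psi(1)\geq\theta$. It is free, so Proposition~\ref{prop:free} applies.
\end{proof}

A fixed rational map is never the base of a free limit orbit, and needs a separate argument. A \emph{loop} at $r$ is a nonempty word $u\in B^*$ such that $\gamma_u^{-1}r\gamma_v=r$ for some $v\in B'^*$.

\begin{lemma}\label{lem:loops}
If $r$ has two non-commuting loops, then $r\in\cS_\epsilon$.
\end{lemma}

\begin{proof}
Let $\alpha_1,\alpha_2$ be the maps of the loops. After squaring they lie in $\operatorname{SL}_2(\ZZ)$. They have no common fixed point: otherwise they would share both, by Galois conjugation, and commute.

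We first make their multipliers multiplicatively independent, by replacing $\alpha_2$ with some $\alpha_1^j\alpha_2$. Let $\mu$ and $\mu_j$ be the top eigenvalues of $\alpha_1$ and $\alpha_1^j\alpha_2$. Then $\mu_j+\mu_j^{-1}=a\mu^j+b\mu^{-j}$, where $a>0$ and $b$ are the diagonal entries of $\alpha_2$ in an eigenbasis of $\alpha_1$. If no $j$ worked, all $\mu_j$ would be powers of the fundamental unit of $\QQ(\mu)$. The convergent sequence $\mu_j/\mu^j$ would then be eventually equal to $a$. This forces $ab=1$, so $\alpha_2$ is triangular in that basis, a contradiction.

Let $\zeta_i$ and $\xi_i$ be the attracting and repelling fixed points of $\alpha_i$, and $\Lambda_i>1$ its multiplier. Then $\zeta_1,\zeta_2\in K\cap rK'$. Repelling fixed points of words are negative, so $\xi_1\notin K\cup rK'$. Put $X_1=(z-\xi_1)^2$ and $P_s=\exp(sX_1)$. The parameters sending $\zeta_1$ to $\zeta_2$ and $\zeta_2$ to $\zeta_1$ have opposite signs. Lemma~\ref{lem:dense} therefore gives $s_-<0<s_+$ with $P_{s_\pm}r\in\cS_\epsilon$.

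Now take any sequence $h=\exp(X)r$ with $X\to0$ and $X\neq0$. Pass to a subsequence along which $X/\|X\|$ converges. After following one of the loops $\alpha_1^e$, $e\in\{0,1,2\}$, we may assume that the limit does not vanish at $\zeta_2$. There is $c>0$ such that, as $i,j\to\infty$,
\[
\Ad\big((\alpha_2^j\alpha_1^i)^{-1}\big)X=\Lambda_1^i\Lambda_2^j\big(c\,X(\zeta_2)X_1+o(\|X\|)\big).
\]
By independence we can choose $i,j\to\infty$ so that $c\Lambda_1^i\Lambda_2^jX(\zeta_2)$ tends to $s_+$ or $s_-$. So $h$ eventually has a descendant in $\cS_\epsilon$. Thus $\cS_\epsilon$ contains a punctured neighborhood of $r$.

Finally, $r$ is rational. Indeed, it conjugates two non-commuting integer matrices to integer matrices, so it spans the kernel of an integral linear map. Hence $r\in\cS_\epsilon$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dichotomy}]
Let $N_n(g)$ count the $n$-minimal words $u$ with $\dist(\gamma_uK,gK')\leq2^{-n}$. It is upper semicontinuous in $g$. Put $Z=\Omega_0\setminus\cS_\epsilon$ and $b_n=\max_ZN_n$. Cutting orbits at time $n$ gives constants $C,c$ such that
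\begin{equation}\label{eq:submult}
N_{n+n'+c}(g)\leq C\,N_n(g)\,b_{n'}\qquad\text{for }g\in\Omega\setminus\cS_\epsilon,\ n\geq n(\Omega).
\end{equation}
We claim that $\kappa=\limsup\frac1n\log b_n$ is not positive. Suppose it is, and fix a large $n_1$. Then some $g\in Z$ satisfies $N_n(g)\geq2^{0.9\kappa n}$ for all $n\geq n_1$. Otherwise, by compactness, this inequality would fail at each point of $Z$ for one of finitely many $n\geq n_1$. Iterating~\eqref{eq:submult} would then give $b_n\ll2^{0.95\kappa n}$.

Assume first that $g$ is irrational. Use the scales of Lemma~\ref{lem:half} with $1/2$ in place of $\epsilon$. By (C3) there is a limit orbit based at $g$ with $\psi(1)\geq0.9\kappa$. It stays in $Z$, so $\psi'\leq\kappa$ by (C2). The set $\{\rho>0,\psi'>0\}$ has measure at most $3/4$, so the orbit is free. By Proposition~\ref{prop:free}, $g\in\cS_\epsilon$, a contradiction.

Assume now that $g$ is rational. Its descendants in $\Omega_0$ all have the same height, so there are finitely many; compare Raney~\cite{Ra}. Join $h$ to $\gamma_u^{-1}h\gamma_v$ by an edge labelled $u$ whenever both are such descendants and $u$ is $n_1$-minimal. Up to its last $O(1)$ letters, each word counted by $N_n(g)$ labels a path in this finite graph. If the labels of the closed paths at each vertex were powers of a single word, the number of labels would grow polynomially. So some vertex has two non-commuting loops. By Lemma~\ref{lem:loops}, $g\in\cS_\epsilon$, again a contradiction.

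This proves the claim. By~\eqref{eq:submult}, property (b) holds outside each $\cS_\epsilon$. Let $\cS=\cS_{\theta/2}$. An irrational $g\in\cS$ gives an intersection of positive dimension, so it violates the bound in (b). It therefore lies in every $\cS_\epsilon$, and $\HD(K\cap gK')\geq\theta$. Having nonempty intersection is a closed condition, so it extends to the rational points of $\cS$. This proves (a), and (c) follows from Lemma~\ref{lem:dense}.
\end{proof}

\section{Markov multiplicities and algorithm complexity}\label{sec:appl}

We need a large Gauss--Cantor set whose points can serve as tails of sequences of Markov value $t$.

\begin{lemma}\label{lem:tails}
Let $t\geq9$ and $s<D(t)$. There is a Gauss--Cantor set $K\supset E_7$ with $\HD(K)>s$ and the following property. If $[0;a_1,a_2,\ldots]$ and $[0;a_{-1},a_{-2},\ldots]$ lie in $K$, possibly after deleting some initial digits at most $7$, then $\lambda_n(\ua)\leq t$ for all $n\neq0$.
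\end{lemma}

\begin{proof}
Since $D(t)\geq\HD(E_3)$, we may assume that $s>2/3$. By Moreira~\cite[Lemma 2]{Mo} there is a Gauss--Cantor set $K(B)$ of dimension larger than $s$ such that all bi-infinite concatenations of words of $B$ have Markov value at most $t$.

There are a word $p$ and digits $a<c<a'$ such that $pa$ and $pa'$ both begin words of $B^*$. To see this, note that appending a digit multiplies the length of a cylinder by at most $1/2$, and by at most $1/5$ if the digit exceeds $1$. As $2^{-2/3}+5^{-2/3}<1$, the absence of such digits would make $\sum_{w\in B^*}q(w)^{-4/3}$ converge. This contradicts $\HD(K(B))>2/3$. Since $q(w)$ is invariant under reversal, there are likewise a word $p'$ and digits $b<c'<b'$ such that $bp'$ and $b'p'$ both end words of $B^*$.

Let $w\in B^*$. In any sequence containing the block $c'p'wpc$, we have $\lambda_n\leq t$ at all positions of the block. Inside $p'wp$ this holds because each tail lies between the two tails given by the extensions above. At the digit $c$, argue in the same way for the left tail, and note that $c$ plus the right tail is less than $a'$. The digit $c'$ is symmetric.

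For suitable large $j$, the sum of $q(w)^{-2s}$ over the $w\in B^*$ of length $j$ is as large as we wish. Let $K$ be defined by the corresponding blocks, together with all words of the same length in the digits $1,\ldots,7$. Then $\HD(K)>s$. At the positions $n\neq0$ outside the blocks, $\lambda_n<9\leq t$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:markov}]
Reversing a sequence preserves its Markov value. So $\cF(t)$ lies in the union of the sets $K_t\cap(t-a_0-K_t)$ for $1\leq a_0\leq t$. The map $y\mapsto t-a_0-y$ is irrational when $t$ is, and Theorem~\ref{thm:upper} gives the first assertion. For $t\geq9$ the bound equals $2D(t)-1$, because $D(t)>2/3$.

For the lower bound we use a theorem of Hunt, Kan and Yorke~\cite[Theorem 1]{HKY}. If two Cantor sets have thickness larger than $1+\sqrt2$ and each meets the interior of the convex hull of the other, then their intersection contains a Cantor set of positive thickness. It therefore has positive dimension.

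The convex hull of $E_7$ is $[e_-,e_+]$, with $e_+=(\sqrt{77}-7)/2=0.8874\ldots$ and $e_-=e_+/7$. In each cylinder remove the gaps between the digits $a$ and $a+1$, in the order $a=1,\ldots,6$. The two ratios of bridge to gap are at least
\[
\frac{e_+-e_-}{1-e_++e_-}>3\qquad\text{and}\qquad\frac{6-a+e_+-e_-}{1-e_++e_-}\cdot\frac{a+e_+}{7+e_+}>2.7 .
\]
So $E_7$ has thickness larger than $2.7$. Choose $a_0$ with $t-a_0\in[1/2,3/2)$. The hulls of $E_7$ and $t-a_0-E_7$ have the same length and overlap in an interval. Hence these two sets meet in positive dimension.

Let $K$ be given by Lemma~\ref{lem:tails}, with $s>2/3$. Then $K\cap(t-a_0-K)$ has positive dimension and is contained in $\cF(t)$. For irrational $t$, Theorem~\ref{thm:dichotomy} shows that its dimension is at least $2s-1$. Let $s\to D(t)$.

If $t$ is an integer, take $a_0=t-1$ and use the identity $[0;2,w]+[0;1,1,w]=1$ with $[0;w]\in K$. This gives $\HD(\cF(t))\geq s$. As $\cF(t)\subset K_t$, we obtain $\HD(\cF(t))=D(t)$.
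\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:algo}]
We may assume that $t\in[-1,3]$. Let $g(y)=t-y$. For $n=0,1,\ldots,\lceil\log Q\rceil+2$, list the pairs $(u,v)\in\cP_n$ for which $\gamma_u[0,1]+\gamma_v[0,1]$ is within $1/Q$ of $t$. Each list is computed from the previous one. By Theorem~\ref{thm:dichotomy}(b), there is a constant $C$ such that the $n$-th list has at most $C2^{\epsilon n/2}$ entries whenever $g\notin\cS$.

If a list is empty, reject. If a list exceeds this bound, stop and accept: in that case $g\in\cS$, so $t\in K+K'$. If the last list is nonempty, accept, since then $\dist(t,K+K')<2/Q$. The algorithm handles $O(Q^{\epsilon/2})$ pairs, each at a cost polynomial in $\log Q$.
\end{proof}

\end{document}
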